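\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,algorithm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
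\newcommand{\bI}{\mathbf{I}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\btheta}{\bm{\theta}}
\newcommand{\bvt}{\bm{\vartheta}}
\newcommand{\bmu}{\bm{\mu}}
\newcommand{\bdelta}{\bm{\delta}}
\newcommand{\bzeta}{\bm{\zeta}}
\newcommand{\bxi}{\bm{\xi}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title{Optimal Sample and Label Complexity of Testing Halfspaces under the Gaussian Distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of deciding, from i.i.d.\ examples $(\bx_i,f(\bx_i))$ with $\bx_i\sim N(\bm 0,\bI_d)$, whether $f:\R^d\to\{0,1\}$ is a halfspace or is $\eps$-far from every halfspace. About $\sqrt d$ examples are needed for constant $\eps$, but the dependence on $\eps$ was open, and for $\eps\le d^{-1/3}$ no tester was known to beat the $\Theta(d/\eps)$ examples needed for learning. We show that the sample complexity is
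\[
\Theta\big(\min\{\sqrt d/\eps^2,\ d^{3/4}/\eps\}\big)
\]
for all $d\ge1$ and $\eps\le 1/60$. Testing is therefore cheaper than learning by a factor $\Omega(d^{1/4})$ at every accuracy. The tester fits a coarse halfspace and corrects it with a $U$-statistic of the residuals, adapting the debiasing step that Chen and Mazumdar \cite{CM26} devised for logistic regression. We also close the gap between $\Omega((d/\log d)^{1/3})$ and $O(\sqrt{d\log d})$ left by Balcan, Blais, Blum and Yang \cite{BBBY12} for active testing: the label complexity is $\Theta(\sqrt{d/\log d}/\eps^2)$ whenever $\eps\ge d^{-1/4+\gamma}$ for a fixed $\gamma>0$.
\end{abstract}

\section{Introduction}\label{sec:intro}
Before fitting a linear classifier, one would like to know whether the labels come from a linear classifier at all. Let $\cH$ be the class of halfspaces $\bx\mapsto\one\{\bu^\top\bx>b\}$ on $\R^d$, together with the two constant functions. For a measurable $f:\R^d\to\{0,1\}$, put
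\[
\dist(f,\cH):=\inf_{h\in\cH}\Prob\big(f(\bx)\ne h(\bx)\big),\qquad \bx\sim N(\bm0,\bI_d),
\]
and call $f$ \emph{$\eps$-far} if $\dist(f,\cH)\ge\eps$. This paper concerns $n^*(d,\eps)$, the number of random labeled examples needed to tell halfspaces from $\eps$-far functions. Unless stated otherwise, $C$ and $c$ are positive universal constants that may change between occurrences, and $\lesssim,\gtrsim,\asymp$ hide such constants.

The benchmark is learning, which takes $\Theta(d/\eps)$ Gaussian examples \cite{Long95,BL13,BHMZ20}. A proper learner yields a tester \cite{GGR98}, so $n^*\lesssim d/\eps$. When the distribution of $\bx$ is arbitrary and unknown, this bound was recently shown to be tight \cite{CFHPS26}. Under the Gaussian distribution one can do better. Matulef, O'Donnell, Rubinfeld and Servedio \cite{MORS10} showed that halfspaces are robustly characterized by the two numbers $\E f(\bx)$ and $\|\E[f(\bx)\bx]\|_2$; see also \cite{Eldan15,Harms19}. Balcan, Blais, Blum and Yang \cite{BBBY12} estimated the second number with a $U$-statistic, and proved for constant $\eps$ that
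\[
\sqrt{d/\log d}\lesssim n^*\lesssim\sqrt{d\log d}.
\]
Kong and Valiant \cite{KV18} obtained related upper and lower bounds of order $\sqrt d$ for estimating the noise level of linear models. Harms \cite{Harms19} gave a tester with $\tilde O(\sqrt d/\eps^7)$ examples for all rotation-invariant distributions. In the relative-error model, the analysis of a similar statistic in \cite{CDHNSY26} leads to the sharper expression $\sqrt d/\eps^2+1/\eps^4$, up to logarithmic factors in the volume of $f$. If we credit the $U$-statistic with this rate in the present model as well, the best available bound is
\begin{equation}\label{eq:prior}
n^*(d,\eps)\lesssim\min\bigg\{\frac{\sqrt d}{\eps^2}+\frac1{\eps^4},\ \frac d\eps\bigg\}.
\end{equation}
For $\eps\le d^{-1/3}$ this is the cost of learning. We know of no earlier lower bound in which $d$ and $1/\eps$ multiply.

The paper \cite{BBBY12} also introduced \emph{active testing}, in which the tester receives polynomially many unlabeled points and pays only for the labels that it requests. For constant $\eps$, it placed the number of labels needed for halfspaces between
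\begin{equation}\label{eq:prioractive}
\Omega\big((d/\log d)^{1/3}\big)\qquad\text{and}\qquad O\big(\sqrt{d\log d}\big),
\end{equation}
and we are not aware of a later improvement. These results leave three questions open:
\begin{itemize}
\item What is the order of $n^*(d,\eps)$, jointly in $d$ and $\eps$?
\item Does testing remain cheaper than learning as $\eps\to0$?
\item What is the label complexity of active testing?
\end{itemize}

Our starting point is an idea from a different problem. To estimate the parameter norm in logistic regression, Chen and Mazumdar \cite{CM26} fit a pilot direction on part of the sample. They then recover the part of $\|\E[y\bx]\|_2^2$ that the pilot misses by a $U$-statistic of \emph{residual-weighted} covariates. Most residuals are small, so this statistic fluctuates far less than the $U$-statistic of the raw labels. (Quadratic corrections of plug-in estimators have a long history; see, e.g., \cite{BR88}.) We show that the same device works with no model for the labels, and with a pilot whose error is much larger than $\eps$. Our contributions are the following.
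\begin{itemize}
\item In Theorem \ref{thm:lower}, we prove that $n^*(d,\eps)\gtrsim\min\{\sqrt d/\eps^2,\,d^{3/4}/\eps\}$.
\item In Algorithm \ref{alg}, we give an efficient debiased tester. Theorem \ref{thm:upper} shows that it matches this lower bound up to a universal constant. It improves on \eqref{eq:prior} whenever $\eps\ll d^{-1/4}$, and by a factor $d^{1/4}$ when $\eps\le d^{-1/3}$.
\item In Theorem \ref{thm:active}, we show that active testing takes $\Theta(\sqrt{d/\log d}/\eps^2)$ labels for $\eps\ge d^{-1/4+\gamma}$. This improves both sides of \eqref{eq:prioractive}.
\end{itemize}

Several ingredients of the proofs have precedents. Our hard functions are halfspaces with Gaussian noise added before thresholding. Such functions are used in \cite{CFHS26}, and comparisons between the Gaussian laws of the unthresholded labels appear in \cite{BBBY12,CFHS26}. These comparisons break down once $n>d$. To go further, we absorb the noise into the normal vector through a pseudoinverse, as is done in \cite{CFHPS26} for $n=o(d)$. The new steps are to do this only for the points near the boundary, and to control the resulting change of the posterior to second order. Our tester also certifies the variance of its own statistic, in the spirit of \cite{CFHS26}.

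Sections \ref{sec:passive} and \ref{sec:active} present the results on sample-based and active testing. The three theorems are proved in Sections \ref{sec:prooflower}--\ref{sec:proofactive}, and Section \ref{sec:conclude} has concluding remarks. The appendices contain Gaussian moment bounds and the published results that we use.

\section{Sample-Based Testing}\label{sec:passive}
We first fix the model.
\begin{defn}[Sample-based tester]
An $\eps$-tester with $n$ examples receives $(\bx_i,y_i)_{i=1}^n$, where the $\bx_i\sim N(\bm0,\bI_d)$ are independent and $y_i=f(\bx_i)$. It must accept with probability at least $2/3$ if $f\in\cH$, and reject with probability at least $2/3$ if $f$ is $\eps$-far. The least possible $n$ is $n^*(d,\eps)$.
\end{defn}

Let $\varphi$ and $\bar\Phi$ be the density and the upper tail function of $N(0,1)$. We will often use the function $I(p):=\varphi(\bar\Phi^{-1}(p))$, set to zero outside $(0,1)$. On $(0,1)$ it satisfies $I'=\bar\Phi^{-1}$ and $I''=-1/I$. By concavity, $I(p')/I(p)$ lies between $p'/p$ and $(1-p')/(1-p)$. Since $I(3/4)>0.3$, it follows that
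\begin{equation}\label{eq:Ifacts}
I(p)\ge0.4p\quad\text{and}\quad 0.7\le \frac{I(p')}{I(p)}\le1.3\qquad\text{if } 0<p\le\tfrac34,\ \ |p'-p|\le\tfrac p{10}.
\end{equation}
To a function $f$ with $0<\E f<1$ we attach
\begin{equation}\label{eq:matched}
p:=\E f(\bx),\quad \bc:=\E[f(\bx)\bx],\quad \bv:=\frac{\bc}{\|\bc\|_2},\quad t:=\bar\Phi^{-1}(p),\quad \ell(\bx):=\bv^\top\bx-t,\quad g:=\one\{\ell>0\},
\end{equation}
where $\bv$ is any unit vector if $\bc=\bm0$. If $f\in\cH$, then $g=f$ and $\|\bc\|_2=I(p)$. If $f$ is $\eps$-far, then $I(p)^2-\|\bc\|_2^2\gtrsim\eps^2$; see Lemma \ref{lem:margin}.

\subsection{Lower Bound}
\begin{theorem}[Lower bound for sample-based testing]\label{thm:lower}
There is a universal constant $c>0$ such that, for all $d\ge1$ and $0<\eps\le1/60$,
\[
n^*(d,\eps)\ge c\min\bigg\{\frac{\sqrt d}{\eps^2},\ \frac{d^{3/4}}{\eps}\bigg\}.
\]
\end{theorem}
The full proof is in Section \ref{sec:prooflower}.
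\begin{proof}[Proof Sketch for Theorem \ref{thm:lower}]
We compare a random halfspace with the same halfspace under Gaussian noise of size $\sigma\asymp\eps$. For $n\le d/4$, even the unthresholded labels cannot be told apart unless $\sigma^2n\gtrsim\sqrt d$. For larger $n$, choose a width $\omega\asymp d/n$ so that fewer than $d/4$ points lie within distance about $\omega$ of the boundary. The noise on these points can be reproduced exactly by a Gaussian perturbation of the normal vector. This perturbation runs a heat flow on the posterior of the normal vector, and moves it by $O(\sigma^2\sqrt d/\omega^2)=O(\sigma^2n^2/d^{3/2})$ in total variation.
\end{proof}

\subsection{An Optimal Tester}
A \emph{pilot} is a pair $(h,\bx_0)\in\cH\times\R^d$ with $\E[h(\bx)(\bx-\bx_0)]=\bm0$. Thus either $\bx_0$ is the Gaussian centroid of $\{h=1\}$, or $h\equiv0$ and $\bx_0$ is arbitrary. Given a pilot, we write
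\[
r:=f(\bx)-h(\bx),\qquad \bw:=r\,(\bx-\bx_0),\qquad q:=\Prob(r\ne0),\qquad \bmu:=\E\bw,
\]
so that $\bc=p\bx_0+\bmu$. Algorithm \ref{alg} finds a pilot with small $q$ and estimates $\|\bc\|_2^2$ through this decomposition. Its universal constants are chosen large, in the order $L,K,C_0$.

\begin{algorithm}[ht!]
\caption{A Debiased Halfspace Tester}\label{alg}
\textbf{Input:} four independent blocks of $m:=\lceil C_0\eta\sqrt d/\eps^2\rceil$ examples, where $\eta:=\min\{1,d^{1/4}\eps\}$.

\medskip
\textbf{Step 1: Volume estimation (block 1).} Let $\check p$ be the fraction of positive labels. If $\check p>1/2$, replace $f$ by $1-f$ and $\check p$ by $1-\check p$. Accept if $\check p\le\eps/2$.

\medskip
\textbf{Step 2: Pilot (blocks 2 and 3).} Below, $\bx_0:=\bm0$ if it would otherwise be undefined.
\begin{itemize}
\item[(a)] If $\eta=1$, set $h:=0$ and $\bx_0:=\bm0$.
\item[(b)] If $\eta<1$ and $\check p\le K\eta$, set $h:=0$ and $\bar\eta:=2K\eta$, and let $\bx_0$ be the average of the positive points of block 2.
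\item[(c)] Otherwise, let $h$ be the hard-margin support vector machine fitted to block 2. Reject if block 2 is not separable, or if $h$ errs on more than $m\eta/2$ points of block 3. Set $\bx_0:=\E[\bx\mid h(\bx)=1]$ and $\bar\eta:=\eta$.
\end{itemize}

\textbf{Step 3: Debiasing (block 4).} Put $r_i:=y_i-h(\bx_i)$ and $\bw_i:=r_i(\bx_i-\bx_0)$, with averages $\bar r$ and $\bar\bw$. In cases (b) and (c), reject unless
\begin{equation}\label{eq:check}
\Big\|\sum_{i=1}^m\bw_i\bw_i^\top\Big\|_{\op}\le Lm\bar\eta.
\end{equation}
Compute
\[
\hat p:=\E h(\bx)+\bar r,\qquad \hat B:=\frac1{m(m-1)}\sum_{i\ne j}\bw_i^\top\bw_j,\qquad \hat S:=\hat p^2\|\bx_0\|_2^2+2\hat p\,\bx_0^\top\bar\bw+\hat B.
\]
\textbf{Output:} accept if $T:=I(\hat p)^2-\hat S\le\eps^2/1000$, and reject otherwise.
\end{algorithm}

The statistic $\hat B$ is the counterpart of the correction term in \cite[Algorithm 1]{CM26}. To see what Step 3 achieves, fix a pilot and let
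\[
\hat\bc:=\hat p\bx_0+\bar\bw=\E[h(\bx)\bx]+\frac1m\sum_{i=1}^mr_i\bx_i,\qquad \delta_0:=\hat p-p.
\]
An oracle that knew the direction $\bv$ could compare $I(\hat p)$ with $\bv^\top\hat\bc$. The first lemma shows that the leading fluctuations of these two quantities cancel. What remains is a nonnegative term that vanishes on halfspaces, and a noise term that involves only the two halfspaces $g$ and $h$.

\begin{lem}[The oracle statistic]\label{lem:oracle}
We have $I(p)+t\delta_0-\bv^\top\hat\bc=A_m-D_m$, where
\[
A_m:=\frac1m\sum_{i=1}^m|\ell(\bx_i)|\one\{f(\bx_i)\ne g(\bx_i)\},\qquad D_m:=\frac1m\sum_{i=1}^m[(g-h)\ell](\bx_i)-\E[(g-h)\ell].
\]
\end{lem}
\begin{proof}
Since $(f-h)\ell=(g-h)\ell-|\ell|\one\{f\ne g\}$,
\[
\bv^\top\hat\bc-t\hat p=\E[h\ell]+\frac1m\sum_{i=1}^mr_i\ell(\bx_i)=\E[g\ell]+D_m-A_m.
\]
It remains to substitute $\E[g\ell]=I(p)-tp$.
\end{proof}

The second lemma shows that $\hat S$ imitates the oracle without knowing $\bv$. We write $[a]_+:=\max\{a,0\}$.

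\begin{lem}[Debiasing]\label{lem:debias}
Suppose that $q\le p$ and $m\ge2$, and let $F:=\|\E\bw\bw^\top\|_{\rm F}$. There is a random variable $\mathcal E\ge0$ with $\E\mathcal E\le9F/m$ such that $\big|\hat S-[\bv^\top\hat\bc]_+^2\big|\le\mathcal E$ whenever $\hat p\ge0$.
\end{lem}
\begin{proof}
Let $\bdelta:=\bar\bw-\bmu$ and $Q:=\frac1{m(m-1)}\sum_{i\ne j}(\bw_i-\bmu)^\top(\bw_j-\bmu)$. Then $\hat B=\|\bmu\|_2^2+2\bmu^\top\bdelta+Q$, so
\[
\hat S=\|\hat\bc\|_2^2-\|\bdelta\|_2^2+Q.
\]
Next, $\hat\bc=(\hat p/p)\bc+\bzeta$ with $\bzeta:=\bdelta-\delta_0\bmu/p$. As $\bc=\|\bc\|_2\bv$, we obtain $\|\hat\bc\|_2^2=(\bv^\top\hat\bc)^2+\|\bzeta\|_2^2-(\bv^\top\bzeta)^2$. If $\hat p\ge0$, then $\bv^\top\hat\bc\ge\bv^\top\bzeta$, and hence $0\le(\bv^\top\hat\bc)^2-[\bv^\top\hat\bc]_+^2\le(\bv^\top\bzeta)^2$. We may therefore take
\[
\mathcal E:=(\bv^\top\bzeta)^2+\frac{2|\delta_0\,\bmu^\top\bdelta|}{p}+\frac{\delta_0^2\|\bmu\|_2^2}{p^2}+|Q|.
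\]
We have $\E\delta_0^2\le q/m$, and $\E(\ba^\top\bdelta)^2\le\|\ba\|_2^2F/m$ for fixed $\ba$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:mu}
\|\bmu\|_2^2\le q\,\|\E\bw\bw^\top\|_{\op}\le qF.
\end{equation}
Finally, $\E Q^2=2\|\mathrm{Cov}(\bw)\|_{\rm F}^2/(m(m-1))\le4F^2/m^2$. Since $q\le p$, the four terms of $\mathcal E$ have expectations at most $4F/m$, $2F/m$, $F/m$ and $2F/m$.
\end{proof}

\begin{theorem}[Optimality of Algorithm \ref{alg}]\label{thm:upper}
There are universal constants $L,K,C_0$ such that Algorithm \ref{alg} is an $\eps$-tester for all $d\ge1$ and $0<\eps\le1/2$. Consequently,
\[
n^*(d,\eps)\le C\min\bigg\{\frac{\sqrt d}{\eps^2},\ \frac{d^{3/4}}{\eps}\bigg\}.
\]
\end{theorem}
The full proof is in Section \ref{sec:proofupper}.
\begin{proof}[Proof Sketch for Theorem \ref{thm:upper}]
When $\eta<1$, the $m$ examples suffice for a pilot with error $\eta\asymp d/m$. If $\|\E\bw\bw^\top\|_{\op}\lesssim\eta$, then the error in Lemma \ref{lem:debias} is of order $\eta\sqrt d/m\asymp d^{3/2}/m^2$, and so is $I(p)D_m$. Both fall below the signal $\eps^2$ once $m\gtrsim d^{3/4}/\eps$. A far function need not satisfy this operator norm bound. However, if it often passes \eqref{eq:check}, then it satisfies the bound after a change on a set of measure $O(1/m)$.
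\end{proof}

\begin{rem}[The two regimes]
The two terms meet at $\eps=d^{-1/4}$, where $n^*\asymp d$. For larger $\eps$, Algorithm \ref{alg} is essentially the tester of \cite{BBBY12}, and the new content is the lower bound. For smaller $\eps$ both bounds are new. In that range, testing to accuracy $\eps$ costs as much as learning to the coarser accuracy $d^{1/4}\eps$.
\end{rem}

\section{Active Testing}\label{sec:active}
An active $\eps$-tester \cite{BBBY12} receives a pool of $N$ independent $N(\bm0,\bI_d)$ points and adaptively requests the values of $f$ at no more than $n$ of them. It must meet the same two guarantees as a sample-based tester. Let $n^*_{\rm act}(d,\eps,N)$ be the least possible $n$.

\begin{theorem}[Label complexity of active testing]\label{thm:active}
Fix $\gamma\in(0,1/4)$ and $B\ge3$. There are $c,C,d_0>0$, depending only on $\gamma$ and $B$, such that for $d\ge d_0$, $d^{-1/4+\gamma}\le\eps\le1/60$ and $d^3\le N\le d^B$,
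\[
\frac c{\eps^2}\sqrt{\frac d{\log d}}\le n^*_{\rm act}(d,\eps,N)\le\frac C{\eps^2}\sqrt{\frac d{\log d}}.
\]
\end{theorem}
The full proof is in Section \ref{sec:proofactive}.
\begin{proof}[Proof Sketch for Theorem \ref{thm:active}]
The lower bound again uses noisy halfspaces. We express the likelihood ratio of an adaptive transcript through Cholesky factors, and control these factors uniformly over all query sequences. For the upper bound, the pool lets the tester sample from a Gaussian shifted by about $\sqrt{\log d}$ along a crude estimate of $\bc$. The change in the mean label then reveals $\|\bc\|_2^2$.
\end{proof}

\begin{rem}
By Theorems \ref{thm:lower}, \ref{thm:upper} and \ref{thm:active}, choosing which points to label saves a factor $\Theta(\sqrt{\log d})$ in this range of $\eps$.
\end{rem}

\section{Proof of Theorem \ref{thm:lower}}\label{sec:prooflower}
\subsection{Reduction to Noisy Halfspaces}
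Let $\btheta\in\R^d$ be drawn from a prior. We write $P_\sigma$ for the law of the data when
\[
y_i=\one\{\btheta^\top\bx_i+\sigma\xi_i>0\},
\]
where the $\xi_i$ are $N(0,1)$ variables, independent of each other and of everything else.

\begin{lem}\label{lem:reduction}
Let $\sigma=60\eps\le1$. Every $\eps$-tester, sample-based or active, accepts with probability at least $2/3$ under $P_0$, and at most $1/3+\Prob(\|\btheta\|_2>2)$ under $P_\sigma$.
\end{lem}
\begin{proof}
The first claim is immediate. For the second, fix $\btheta$ with $\|\btheta\|_2\le2$. Every classifier errs on a noisy example with probability at least $\bar\Phi(1)\Prob(|\btheta^\top\bx|\le\sigma)\ge\bar\Phi(1)\varphi(1/2)\sigma\ge3\eps$.

Partition $\R^d$ into cubes of side $1/j$, give each cube an independent $N(0,1)$ variable, and let $f_j(\bx):=\one\{\btheta^\top\bx+\sigma\xi_{{\rm cube}(\bx)}>0\}$. Any fixed number of Gaussian points fall in distinct cubes with probability tending to one as $j\to\infty$. A sample of fixed size labeled by $f_j$ therefore converges in total variation to a noisy sample. It thus suffices to show that $\Prob(\dist(f_j,\cH)<\eps)\to0$.

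Let $\beta>0$. By Lemma \ref{lem:vc}(i), there is an $n'$ such that, with probability at least $1-\beta$, every halfspace errs on more than $2\eps n'$ of $n'$ noisy examples. If $\dist(f_j,\cH)<\eps$, then by Markov's inequality some halfspace errs on at most $2\eps n'$ of $n'$ examples labeled by $f_j$, with probability at least $1/2$. Hence $\limsup_j\Prob(\dist(f_j,\cH)<\eps)\le2\beta$, and $\beta$ is arbitrary.
\end{proof}

\subsection{Fewer Examples Than Dimensions}
\begin{lem}\label{lem:small}
Let $d\ge256$, $1\le n\le d/4$, $\sigma\le1$ and $\btheta\sim N(\bm0,\bI_d/d)$. Then $\|P_0-P_\sigma\|_{\rm TV}\le0.01+C\sigma^2n/\sqrt d$.
\end{lem}
\begin{proof}
Let $\bG:=(\bx_i^\top\bx_j/d)_{i,j\le n}$ and $s:=\sigma^2/(1+\sigma^2)\le1/2$. Given the points, the labels record the signs of a $N(\bm0,\bG)$ vector under $P_0$, and of a $N(\bm0,(1-s)\bG+s\bI)$ vector under $P_\sigma$. By Lemma \ref{lem:singular} with $a=4$, we have $\|\bG^{-1}-\bI\|_{\op}\le C\sqrt{n/d}$ with probability at least $0.99$. Let $\lambda_i\ge-1/2$ be the eigenvalues of $s(\bG^{-1}-\bI)$. On this event, the Kullback--Leibler divergence of the second Gaussian from the first is
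\[
\frac12\sum_{i=1}^n\big(\lambda_i-\log(1+\lambda_i)\big)\le\frac12\sum_{i=1}^n\lambda_i^2\le\frac{C\sigma^4n^2}{d}.
\]
Pinsker's inequality finishes the proof.
\end{proof}

\subsection{More Examples Than Dimensions}
\begin{lem}\label{lem:large}
Let $d\ge256$, $k:=d-1$, $n>d/4$, $\sigma\le1$, and $\btheta=(1,\bvt)$ with $\bvt\sim N(\bm0,\bI_k/k)$. Put $\omega:=k/(64n)\le1/16$ and $\tau:=\sigma^2\sqrt k/\omega^2\asymp\sigma^2n^2/d^{3/2}$. Then
\[
\|P_0-P_\sigma\|_{\rm TV}\le C(\tau+\tau^2+1/d).
\]
\end{lem}
\begin{proof}
\textbf{A periodic experiment.} Let $R$ be a large integer, and let $\chi$ be the $2R$-periodic function equal to $1$ on $(0,R]$ and to $0$ on $(-R,0]$. Draw $N:=2nR$ independent points $(z_i,\ba_i)$, with $z_i$ uniform on $[-R,R)$ and $\ba_i\sim N(\bm0,\bI_k)$ independent of $z_i$. Label them by
\[
\chi(u_i+\sigma\xi_i),\qquad u_i:=z_i+\ba_i^\top\bvt.
\]
Call the resulting law $P_\sigma^R$, and let $\bA$ be the matrix with rows $\ba_i^\top$. The point of this construction is that the $u_i\bmod2R$ are i.i.d.\ uniform and independent of $(\bA,\bvt)$.

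Keep point $i$ with probability $e^{-z_i^2/2}$. The number of kept points is binomial with mean tending to $\sqrt{2\pi}\,n$, so it is at least $n$ with probability $1-O(1/d)$. Given this event, the first $n$ kept points and their labels converge in total variation to $P_\sigma$ as $R\to\infty$. Indeed, they are Gaussian points conditioned on $|z_i|<R$, and their labels agree with the nonperiodic ones if $|u_i+\sigma\xi_i|<R$. The same holds for $\sigma=0$. It therefore suffices to prove the stated bound for $\|P_0^R-P_\sigma^R\|_{\rm TV}$, uniformly in large $R$.

\medskip\noindent\textbf{Marking the points near the boundary.} Let $F$ be the distribution function of the ${\rm Beta}(4,4)$ law, and define
\[
\psi_*(u):=F\big(2-\dist(u,R\mathbb Z)/\omega\big),\qquad \psi_1:=(1-\psi_*)\chi,\qquad\psi_0:=(1-\psi_*)(1-\chi).
\]
These periodic $C^2$ functions sum to one. We have $\psi_*=1$ within distance $\omega$ of $R\mathbb Z$, and $\psi_*=0$ beyond distance $2\omega$. Over a period, $\int\psi_*=6\omega$ and $\int\psi_0=\int\psi_1\ge R/2$. Since $F$ and $1-F$ vanish to fourth order at $0$ and $1$ respectively, each of the three functions satisfies
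\begin{equation}\label{eq:psi}
|\psi'|\le C\omega^{-1}\sqrt\psi,\qquad|\psi''|\le C\omega^{-2}\sqrt\psi.
\end{equation}
Their derivatives vanish outside a set of length $4\omega$ per period.

Give each point, independently, a mark $e_i\in\{*,0,1\}$ that equals $e$ with probability $\psi_e(u_i)$. Let $S:=\{i:e_i=*\}$. Let $\tilde P_\sigma$ be the joint law of $\mathcal O:=(z_i,\ba_i,e_i)_{i\le N}$ and of the labels in $S$. For $i\notin S$, the mark $e_i$ equals the noiseless label, and $\dist(u_i,R\mathbb Z)\ge\omega$. The probability that the noise changes some label outside $S$ is thus at most
\[
N\cdot\frac2R\int_\omega^\infty\Prob(\sigma|\xi_1|\ge s)\,ds\le4n\int_\omega^\infty\frac{3\sigma^4}{s^4}\,ds=\frac{4n\sigma^4}{\omega^3}\le\tau^2.
\]
It follows that $\|P_0^R-P_\sigma^R\|_{\rm TV}\le\tau^2+\|\tilde P_0-\tilde P_\sigma\|_{\rm TV}$.

Let $\bA_S$ consist of the rows of $\bA$ in $S$. Let $\mathcal G$ be the event that $|S|\le k/4$, that the $|S|$ singular values of $\bA_S$ lie in $[\sqrt k/4,2\sqrt k]$, and that $\|\bA\|_{\op}\le3\sqrt N$. The marks are independent of $\bA$, and $|S|$ is binomial with mean $6n\omega\le k/8$. Chebyshev's inequality and Lemma \ref{lem:singular} give $\Prob(\mathcal G^c)\le C/d$.

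\medskip\noindent\textbf{Absorbing the noise.} The law of $\mathcal O$ does not depend on $\sigma$. Condition on $\mathcal O$ and suppose that $\mathcal G$ holds. With $\pi$ the prior density, the conditional density of $\bvt$ is proportional to
\[
\rho(\bvt):=\pi(\bvt)\prod_{i=1}^N\psi_{e_i}(z_i+\ba_i^\top\bvt).
\]
Put $\bH:=\bA_S^\top(\bA_S\bA_S^\top)^{-1}$ and $\bM:=\bH\bH^\top$, with $\bM=\bm0$ if $S$ is empty. Then $\bA_S\bH=\bI$ and $\|\bM\|_{\op}\le16/k$. The label of $i\in S$ equals $\chi\big(z_i+\ba_i^\top(\bvt+\sigma\bH\bxi_S)\big)$. Hence the conditional total variation distance between the two laws of these labels is at most that between the laws of $\bvt$ and $\bvt+\sigma\bH\bxi_S$. The heat equation gives
\[
\rho*N(\bm0,\sigma^2\bM)-\rho=\frac12\int_0^{\sigma^2}\tr(\bM\nabla^2\rho)*N(\bm0,s\bM)\,ds,
\]
and convolution with a probability measure contracts $L^1$. Also, by \eqref{eq:psi}, $\nabla^2\rho$ vanishes wherever $\rho$ does. Dividing by $\int\rho$ and averaging over $\mathcal O$, we obtain
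\begin{equation}\label{eq:heat}
\|\tilde P_0-\tilde P_\sigma\|_{\rm TV}\le\frac Cd+\frac{\sigma^2}4\,\E\big[|W|\one_{\mathcal G}\big],\qquad W:=\frac{\tr(\bM\nabla^2\rho(\bvt))}{\rho(\bvt)}.
\end{equation}

\medskip\noindent\textbf{Bounding $W$.} Let $s_i:=(\psi_{e_i}'/\psi_{e_i})(u_i)$ and $t_i:=(\psi_{e_i}''/\psi_{e_i})(u_i)$. Differentiation gives
\begin{equation}\label{eq:W}
W=\sum_{i\ne j}s_is_j\ba_i^\top\bM\ba_j+\sum_it_i\ba_i^\top\bM\ba_i-2k\sum_is_i\ba_i^\top\bM\bvt+\big(k^2\bvt^\top\bM\bvt-k\tr\bM\big).
\end{equation}
Now condition only on $\bA$ and the marks, which determine $\bM$ and $\mathcal G$. Then $\bvt$ and the $u_i\bmod2R$ are independent, $\bvt$ has its prior law, and $u_i\bmod 2R$ has density proportional to $\psi_{e_i}$. The derivatives of a periodic function integrate to zero over a period, so $s_i$ and $t_i$ are conditionally centered. Let $\lambda_i:=1$ for $i\in S$ and $\lambda_i:=\omega/R$ otherwise. By \eqref{eq:psi}, the conditional second moments $\alpha_i$ of $s_i$ and $\beta_i$ of $t_i$ satisfy $\alpha_i\le C\lambda_i/\omega^2$ and $\beta_i\le C\lambda_i/\omega^4$. On $\mathcal G$, the matrix $\bV:=\sum_i\alpha_i\ba_i\ba_i^\top$ obeys
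\[
\|\bV\|_{\op}\le\frac C{\omega^2}\Big(\|\bA_S\|_{\op}^2+\frac\omega R\|\bA\|_{\op}^2\Big)\le\frac{Ck}{\omega^2}.
\]
On $\mathcal G$, the conditional second moments of the four terms in \eqref{eq:W} are therefore at most
\[
2\tr(\bM\bV\bM\bV)\lesssim\frac k{\omega^4},\qquad\frac C{\omega^4k^2}\sum_i\lambda_i\|\ba_i\|_2^4,\qquad4k\tr(\bM\bV\bM)\lesssim\frac k{\omega^2},\qquad2k^2\|\bM\|_{\rm F}^2\lesssim k.
\]
The second of these has expectation $O(k/\omega^4)$, because the marks are independent of $\bA$ and $\E\sum_i\lambda_i\le8n\omega\le k$. Thus $\E[|W|\one_{\mathcal G}]\lesssim\sqrt k/\omega^2$. Substituting into \eqref{eq:heat} proves the lemma.
\end{proof}

\subsection{Putting the Bounds Together}
\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $\sigma=60\eps$, and suppose that an $\eps$-tester uses $n<c\min\{\sqrt d/\eps^2,d^{3/4}/\eps\}$ examples. Clearly $n\ge1$. If $d$ exceeds a large universal constant $d_1$, both priors above satisfy $\Prob(\|\btheta\|_2>2)\le0.01$. For small $c$, Lemma \ref{lem:small} or Lemma \ref{lem:large} then gives $\|P_0-P_\sigma\|_{\rm TV}\le0.1$. If $d\le d_1$, take $\btheta$ to be a fixed unit vector. The noise changes each label with probability $\arctan(\sigma)/\pi\le\sigma$, so $\|P_0-P_\sigma\|_{\rm TV}\le n\sigma\le60cd_1^{3/4}\le0.1$ for small $c$. Both cases contradict Lemma \ref{lem:reduction}.
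\end{proof}

\section{Proof of Theorem \ref{thm:upper}}\label{sec:proofupper}
The choice of $m$ and $\eta$ ensures that
\begin{equation}\label{eq:m}
m\eps\ge C_0,\qquad\frac{\eta\sqrt d}m\le\frac{\eps^2}{C_0},\qquad\frac{\eta^3}m\le\frac{\eps^4}{C_0},\qquad\text{and}\qquad m\eta\ge C_0d\ \text{ if }\eta<1.
\end{equation}

\subsection{Analysis with a Good Pilot}
We begin with a version of the known stability estimate for $\|\bc\|_2$ \cite{MORS10,Eldan15,Harms19,CDHNSY26}.

\begin{lem}\label{lem:margin}
If $\dist(f,\cH)\ge\eps/2$ and $p\le3/4$, then $\Prob\big(f\ne g,\ |\ell|>\frac\eps{16I(p)}\big)\ge\eps/4$. Moreover, every $\eps$-far $f$ satisfies $I(p)^2-\|\bc\|_2^2\ge\eps^2/64$.
\end{lem}
\begin{proof}
We have $p\ge\eps/2$ and $\Prob(f\ne g)\ge\eps/2$. Also $|t|p\le2I(p)$. For $t\ge0$ this follows from Mills' inequality, and for $t<0$ from $|t|\le0.7$ and \eqref{eq:Ifacts}. With $s:=\eps/(16I(p))$ we get $|t|s\le1/4$, so $\Prob(|\ell|\le s)\le2s\varphi(t)e^{1/4}\le\eps/4$. This proves the first claim. For the second, we may assume $p\le1/2$ by passing to $1-f$. Then $I(p)-\|\bc\|_2=\E[(g-f)\ell]=\E[|\ell|\one\{f\ne g\}]\ge\eps^2/(64I(p))$, and we multiply by $I(p)+\|\bc\|_2\ge I(p)$.
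\end{proof}

Call a pilot \emph{$M$-good for $f$} if
\begin{equation}\label{eq:good}
\frac\eps3\le p\le\frac34,\qquad q\le\min\{p,M\eta\},\qquad\|\E\bw\bw^\top\|_{\op}\le M\eta,\qquad\E[\ell^2\one\{g\ne h\}]\le\frac{M\eta^3}{I(p)^2}.
\end{equation}

\begin{lem}\label{lem:core}
Fix a pilot that is $M$-good for $f$, and let $C_0$ be large enough in terms of $M$. If $f\in\cH$, then $\Prob(T\le\eps^2/1000)\ge0.95$. If $\dist(f,\cH)\ge\eps/2$, then $\Prob(T>\eps^2/1000)\ge0.95$.
\end{lem}
\begin{proof}
In Lemma \ref{lem:debias} we have $F\le M\eta\sqrt d$. By \eqref{eq:m} and \eqref{eq:good},
\[
\E\mathcal E\le\frac{9M\eps^2}{C_0},\qquad\E\delta_0^2\le\frac{M\eps^2}{C_0},\qquad\E\big(I(p)D_m\big)^2\le\frac{M\eps^4}{C_0}.
\]
Let $\kappa:=10^{-4}$. By Markov's inequality, with probability at least $0.97$ each of $\mathcal E$, $\delta_0^2$ and $I(p)|D_m|$ is at most $\kappa\eps^2$. We work on this event. Then $|\delta_0|\le p/10$, so \eqref{eq:Ifacts} applies, and Taylor's theorem gives $|I(\hat p)-I(p)-t\delta_0|\le\delta_0^2/I(p)$. Put $G:=I(\hat p)-\bv^\top\hat\bc$. Lemmas \ref{lem:oracle} and \ref{lem:debias} yield
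\[
|G-A_m|\le\frac{2\kappa\eps^2}{I(p)},\qquad\Big|T-\big(I(\hat p)^2-[I(\hat p)-G]_+^2\big)\Big|\le\kappa\eps^2.
\]
If $f\in\cH$, then $A_m=0$, and $T\le2I(\hat p)|G|+\kappa\eps^2\le6.2\kappa\eps^2<\eps^2/1000$.

Now let $\dist(f,\cH)\ge\eps/2$. Since $m\eps\ge C_0$, with probability at least $0.98$ the event in Lemma \ref{lem:margin} holds for at least $m\eps/8$ of the points. In that case $A_m\ge\eps^2/(128I(p))$ and $G\ge\eps^2/(140I(p))$. Using $I(\hat p)\ge0.7I(p)\ge0.14\eps$, we conclude that
\[
T\ge I(\hat p)\min\{G,I(\hat p)\}-\kappa\eps^2\ge\frac{\eps^2}{200}-\kappa\eps^2>\frac{\eps^2}{1000}.\qedhere
\]
\end{proof}

\subsection{Certifying the Variance}
\begin{lem}\label{lem:certify}
Let $\bw,\bw_1,\dots,\bw_m$ be i.i.d.\ random vectors, and suppose that $\|\sum_i\bw_i\bw_i^\top\|_{\op}\le\Lambda$ with probability at least $1/10$. Then
\[
\Prob(\|\bw\|_2^2>\Lambda)\le\frac3m,\qquad\big\|\E[\bw\bw^\top\one\{\|\bw\|_2^2\le\Lambda\}]\big\|_{\op}\le\frac{40\Lambda}m.
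\]
\end{lem}
\begin{proof}
On the given event, $\|\bw_i\|_2^2\le\Lambda$ for every $i$. Hence $\Prob(\|\bw\|_2^2\le\Lambda)^m\ge1/10$, which gives the first bound. For a unit vector $\ba$, let $Y:=\sum_i(\ba^\top\bw_i)^2\one\{\|\bw_i\|_2^2\le\Lambda\}$. Then ${\rm Var}(Y)\le\Lambda\E Y$ and $\Prob(Y\le\Lambda)\ge1/10$. If $\E Y>2\Lambda$, Chebyshev's inequality gives $1/10\le4\Lambda/\E Y$. In either case $\E Y\le40\Lambda$.
\end{proof}

\subsection{Completing the Proof}
\begin{proof}[Proof of Theorem \ref{thm:upper}]
By Chebyshev's inequality and $m\eps\ge C_0$, with probability at least $0.99$ the error of $\check p$ is at most $\max\{\min(p,1-p),\eps\}/10$. Assume this from now on, and let $f$ denote the function after the possible flip. An $\eps$-far function has $p\ge\eps$ and is not accepted in Step 1. If the algorithm reaches Step 2, then
\[
0.4\eps\le p\le0.55,\qquad|\check p-p|\le p/4.
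\]
In particular, $p\le\bar\eta$ in case (b), and $p\ge0.8K\eta$ in case (c). We record two facts.
\begin{itemize}
\item[(F1)] If $h\equiv0$ and $p\le3/4$, then $q=p$, and \eqref{eq:mills} gives $\E[\ell^2\one\{g\ne h\}]=\E[\ell]_+^2\le Cp^3/I(p)^2$.
\item[(F2)] In case (c), if $q\le\eta$ and $K\ge20$, then $p_h:=\E h$ lies in $[K\eta/2,0.6]$. We then write $h=\one\{\bu^\top\bx>b\}$ with $\|\bu\|_2=1$, so that $\bx_0=\varphi(b)\bu/p_h$. By \eqref{eq:Ifacts}, $\varphi(b)\ge0.2K\eta$, and $I(p')/\varphi(b)\in[0.7,1.3]$ whenever $|p'-p_h|\le\eta$.
\end{itemize}
In case (a), $\E\bw\bw^\top\preceq\bI_d$ and $\eta=1$. By (F1) the pilot is $C$-good, and Lemma \ref{lem:core} gives both guarantees. We turn to cases (b) and (c).

\medskip\noindent\textbf{Completeness.} Let $f\in\cH$, so that $g=f$. We claim that, with probability at least $0.98$, Step 2 does not reject and
\begin{equation}\label{eq:split}
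q\le\bar\eta,\qquad\bw=\bw^\circ+r\bP\bx,\qquad\E\|\bw^\circ\|_2^2\le C\bar\eta,
\end{equation}
where $\bP$ is an orthogonal projection, $\bP\bx$ is independent of $r$, and $C$ does not depend on $L,K,C_0$.

In case (b), take $\bP:=\bI_d-\bv\bv^\top$. A positive point has mean $\bc/p$ and, by \eqref{eq:mills}, variance $O(1)$ in every direction. With probability at least $0.99$, block 2 contains at least $mp/2$ positive points. Given this, $\E\|\bx_0-\bc/p\|_2^2\le Cd/(mp)\le C\eta/(C_0p)$. So $p\|\bx_0-\bc/p\|_2^2\le\eta$ with probability at least $0.98$. On this event, $\bw^\circ=r(\bv\bv^\top\bx-\bx_0)$ satisfies $\E\|\bw^\circ\|_2^2\le Cp+\eta\le C\bar\eta$.

In case (c), Lemma \ref{lem:vc}(ii) and $m\eta\ge C_0d$ give $q\le\eta/4$ with probability at least $0.99$. Such an $h$ passes the test on block 3 with probability at least $0.99$. Let $\bP$ project onto the orthogonal complement of ${\rm span}(\bu,\bv)$. By (F2), Lemma \ref{lem:geometry}(i) applies with $\rho=\eta$ when $K$ is large. It gives \eqref{eq:split}, and also the last condition in \eqref{eq:good}. This proves the claim.

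By \eqref{eq:split}, $\|\E\bw\bw^\top\|_{\op}\le C\bar\eta$. Together with (F1) and (F2), this shows that the pilot is $M$-good for some $M=M(K)$. Applying Lemma \ref{lem:singular} conditionally on $r_1,\dots,r_m$ gives
\[
\E\Big\|\sum_i\bw_i\bw_i^\top\Big\|_{\op}\le2m\E\|\bw^\circ\|_2^2+C(mq+d)\le C'm\bar\eta,
\]
with $C'\ge1$ universal. We set $L:=100C'$, so that \eqref{eq:check} holds with probability at least $0.99$. By Lemma \ref{lem:core}, the algorithm accepts with overall probability at least $0.9$.

\medskip\noindent\textbf{Soundness.} Let $f$ be $\eps$-far. In case (c), block 3 rejects a pilot with $q>\eta$ with probability at least $0.99$. In both cases we may therefore fix a pilot with $q\le\bar\eta$. We show that Step 3 then accepts with probability at most $1/10$.

This is clear if \eqref{eq:check} holds with probability less than $1/10$. Otherwise, put $\Lambda:=Lm\bar\eta$. Define $f'$ to equal $h$ where $\|\bw\|_2^2>\Lambda$ and to equal $f$ elsewhere, and use primes for the quantities attached to $f'$. Lemma \ref{lem:certify} gives
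\[
\dist(f',\cH)\ge\eps-\frac3m\ge\frac\eps2,\qquad q'\le q\le\bar\eta,\qquad\|\E\bw'\bw'^\top\|_{\op}\le40L\bar\eta.
\]
In particular $p'\ge\eps/2$. Whenever \eqref{eq:check} holds, $f$ and $f'$ agree on block 4 and give the same value of $T$. By Lemma \ref{lem:core}, it remains to show that the pilot is $M$-good for $f'$ with $M=M(L,K)$.

In case (b) this follows from (F1), since $p'\le p\le\min\{\bar\eta,0.55\}$. In case (c), $|p'-p_h|\le\eta$, so (F2) gives $q'\le p'\le3/4$. Only the last condition in \eqref{eq:good} is left. By \eqref{eq:mu},
\[
\bc'=\frac{p'}{p_h}\varphi(b)\bu+\bmu',\qquad\|\bmu'\|_2\le\sqrt{40L}\,\eta.
\]
If $K$ is large in terms of $L$, then (F2) gives $\bu^\top\bc'\ge\varphi(b)/2$. Hence $\bu^\top\bv'>0$, and the component of $\bv'$ orthogonal to $\bu$ has norm at most $13\sqrt L\,\eta/\varphi(b)$. Since the derivative of $\bar\Phi^{-1}$ is $-1/I$, we also have $|t'-b|\le2\eta/\varphi(b)$. For large $K$, Lemma \ref{lem:geometry}(ii) applies with $\rho=13\sqrt L\,\eta$ and gives the required bound.

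Finally, we choose $C_0$ large enough for the values of $M$ above. An $\eps$-far function is then accepted with probability at most $0.12$.
\end{proof}

\section{Proof of Theorem \ref{thm:active}}\label{sec:proofactive}
In this section constants may depend on $\gamma$ and $B$, and $d$ is large.

\subsection{The Lower Bound}
Let $\btheta\sim N(\bm0,\bI_d/d)$ and $\sigma=60\eps$. We may assume that the tester queries exactly $n$ distinct points, with $1\le n\le\sqrt d/\eps^2\le d^{1-2\gamma}$. Under $P_\sigma$, we answer a query at $\bx_j$ with the real number $(\btheta^\top\bx_j+\sigma\xi_j)/\sqrt{1+\sigma^2}$, which determines the label; under $P_0$ we answer with $\btheta^\top\bx_j$. For a sequence $J=(j_1,\dots,j_n)$ of distinct indices, put $\bE_J:=(\bx_{j_s}^\top\bx_{j_t}/d)_{s,t}-\bI_n$. Given the pool, the answers at a fixed $J$ have law $N(\bm0,\bI+\lambda\bE_J)$. Here $\lambda=1$ under $P_0$, and $\lambda=\lambda_\sigma:=1/(1+\sigma^2)$ under $P_\sigma$.

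\medskip\noindent\textbf{A uniform bound over query sequences.} Let $\Gamma(\bB)$ be the lower triangular part of an $n\times n$ matrix $\bB$, with the diagonal halved. Splitting the triangle into dyadic rectangles gives the classical bound $\|\Gamma(\bB)\|_{\op}\le\kappa\|\bB\|_{\op}$, where $\kappa:=1+\lceil\log_2n\rceil$.

For fixed $J$ and unit vectors $\ba,\bb$, the variable $\ba^\top\Gamma(\bE_J)\bb$ is a centered Gaussian quadratic form with matrix $\Gamma(\ba\bb^\top)\otimes\bI_d/d$. This matrix has Frobenius norm at most $d^{-1/2}$ and operator norm at most $1/d$. Apply Lemma \ref{lem:hw}, and take a union bound over the at most $N^n$ sequences and over $\ba,\bb$ in a $1/4$-net of size $9^n$. With probability at least $0.99$,
\[
\max_J\|\Gamma(\bE_J)\|_{\op}\le\delta:=C\sqrt{\frac{n\log N}d}.
\]
Fix such a pool, and fix the internal randomness of the tester. For large $d$ we have $\kappa^2\delta\le1/4$. In particular, $\|\bE_J\|_{\op}\le2\delta\le1/2$.

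\medskip\noindent\textbf{Cholesky factors.} For $\lambda\in[0,1]$, let $\bI+\lambda\bE_J=\bL_\lambda\bL_\lambda^\top$ be the Cholesky factorization, and put $\bU_\lambda:=\bL_\lambda^{-1}$. Both $\bL_\lambda$ and $\bU_\lambda$ have operator norm at most $\sqrt2$. Differentiating in $\lambda$ gives $\bU_\lambda\dot\bL_\lambda+(\bU_\lambda\dot\bL_\lambda)^\top=\bU_\lambda\bE_J\bU_\lambda^\top$. Since $\bU_\lambda\dot\bL_\lambda$ is lower triangular,
\[
\dot\bU_\lambda=-\Gamma(\bU_\lambda\bE_J\bU_\lambda^\top)\,\bU_\lambda.
\]
This first yields $\|\bU_\lambda-\bI\|_{\op}\lesssim\kappa\delta$, so $\|\bU_\lambda\bE_J\bU_\lambda^\top-\bE_J\|_{\op}\lesssim\kappa\delta^2$. Using the identity again, $\|\dot\bU_\lambda\|_{\op}\lesssim\delta+\kappa^2\delta^2\lesssim\delta$. Therefore $\bD_J:=(\bU_1-\bU_{\lambda_\sigma})\bL_{\lambda_\sigma}$ satisfies $\|\bD_J\|_{\op}\lesssim\sigma^2\delta$ for every $J$.

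\medskip\noindent\textbf{The likelihood ratio.} Let $\bY\in\R^n$ be the vector of answers, and let $J=J(\bY)$ be the query sequence. The index $j_t$ depends only on $Y_1,\dots,Y_{t-1}$. Multiplying conditional densities shows that the density of the transcript at $\bY$ is that of $N(\bm0,\bI+\lambda\bE_{J(\bY)})$. Under $P_\sigma$, the vector $\bW:=\bU_{\lambda_\sigma}\bY$ consists of the normalized prediction errors, so each $W_t$ is $N(0,1)$ and independent of the past. Since $\bU_1\bY=\bW+\bD_J\bW$, the log-likelihood ratio of $P_\sigma$ to $P_0$ is
\[
\bW^\top\bD_J\bW+\frac12\|\bD_J\bW\|_2^2-\sum_{t=1}^n\log\big(1+(\bD_J)_{tt}\big).
\]
The matrix $\bD_J$ is lower triangular, and its row $t$ depends only on $j_1,\dots,j_t$. Hence $\E\bW^\top\bD_J\bW=\E\tr\bD_J$. As $x-\log(1+x)\le x^2$ for $|x|\le1/2$, the Kullback--Leibler divergence is at most
\[
\frac{3n}2\max_J\|\bD_J\|_{\op}^2\lesssim\frac{\eps^4n^2\log N}d.
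\]
By Pinsker's inequality and Lemma \ref{lem:reduction}, the right side must be bounded below by a positive constant. This proves the lower bound.\qed

\subsection{The Upper Bound}
Let $k:=\lceil2/\gamma\rceil$. Choose extrapolation weights $\beta_0,\dots,\beta_k$ such that $\nu_i:=\sum_j\beta_j(j/k)^i$ equals $\one\{i=1\}$ for $0\le i\le k$. They exist because the system is a Vandermonde system, and $|\nu_i|\le C$ for all $i$. For a large constant $C_1$, put
\[
\tau^2:=\frac\gamma2\log d,\qquad m:=\bigg\lceil\frac{C_1\sqrt d}{\tau\eps^2}\bigg\rceil\le d^{1-2\gamma},\qquad\lambda:=\tau\sqrt{\frac m{200d}}.
\]
The tester labels $m$ pool points, and computes $\hat p:=\frac1m\sum_iy_i$ and $\ba:=\frac\lambda m\sum_iy_i\bx_i$. It rejects if $\|\ba\|_2>\tau$. This has probability at most $0.01$, because $\E\|\ba\|_2^2\le\lambda^2(1+d/m)\le\tau^2/100$. Otherwise, for $j=0,\dots,k$, it labels $m$ fresh points with law $N(j\ba/k,\bI_d)$ and records their mean label $\tilde p_j$. It accepts if and only if
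\[
I(\hat p)^2-\tilde S\le\frac{\eps^2}{128},\qquad\text{where }\ \tilde S:=\frac1\lambda\sum_{j=0}^k\beta_j\tilde p_j.
\]
The tester uses $(k+2)m\lesssim\sqrt{d/\log d}/\eps^2$ labels.

\medskip\noindent\textbf{Sampling from the pool.} The density of $N(\bb,\bI_d)$ with respect to $N(\bm0,\bI_d)$ is $e_{\bb}(\bx):=\exp(\bb^\top\bx-\|\bb\|_2^2/2)$. Keep a fresh pool point with probability $\min\{1,e_{\bb}(\bx)/d^{3/2}\}$. For $\|\bb\|_2\le\tau$,
\[
\E[e_{\bb}-d^{3/2}]_+\le d^{-3/2}\,\E e_{\bb}^2\le d^{\gamma/2-3/2}=o(1/d).
\]
So a point is kept with probability at least $d^{-3/2}/2$, and the law of a kept point is within $o(1/d)$ of $N(\bb,\bI_d)$ in total variation. A pool of size $d^3$ therefore supplies all the required points, up to total error $o(1)$. From now on we treat these samples as exact.

\medskip\noindent\textbf{Accuracy of $\tilde S$.} Let $\phi_{\ba}(\bx):=\sum_j\beta_je_{j\ba/k}(\bx)-\ba^\top\bx$ and $\Delta(\ba):=\E_{\bx}[f\phi_{\ba}]$. Then
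\[
\E[\lambda\tilde S\mid\ba]=\ba^\top\bc+\Delta(\ba),\qquad{\rm Var}(\lambda\tilde S\mid\ba)\le C/m.
\]
From $\E e_{\bb}e_{\bb'}=\exp(\bb^\top\bb')$ and $\E[e_{\bb}\bx]=\bb$ we obtain
\[
\mathcal K(\ba,\ba'):=\E_{\bx}[\phi_{\ba}\phi_{\ba'}]=\sum_{i>k}\nu_i^2\frac{(\ba^\top\ba')^i}{i!}.
\]
Let $\ba'$ be an independent copy of $\ba$, and let $s(\ba):={\rm sign}(\Delta(\ba))\one\{\|\ba\|_2\le\tau\}$. The Cauchy--Schwarz inequality in $\bx$ gives
\begin{equation}\label{eq:remainder}
\big(\E[|\Delta(\ba)|\one\{\|\ba\|_2\le\tau\}]\big)^2\le\E_{\bx}\big(\E_{\ba}[s(\ba)\phi_{\ba}(\bx)]\big)^2\le\E\big[|\mathcal K(\ba,\ba')|\one\{\|\ba\|_2,\|\ba'\|_2\le\tau\}\big].
\end{equation}
Since ${\rm Cov}(f(\bx)\bx)\preceq\bI_d$ and $\|\bc\|_2\le1$, the variable $\ba^\top\ba'$ has mean in $[0,\lambda^2]$ and variance at most $\lambda^4(2/m+d/m^2)\le\tau^4/d$. As $\lambda^2=o(d^{-\gamma/2})$, Chebyshev's inequality gives $\Prob(|\ba^\top\ba'|>d^{-\gamma/2})\lesssim\tau^4d^{\gamma-1}$. On this event we use $|\mathcal K|\lesssim e^{\tau^2}=d^{\gamma/2}$. Off it, $|\mathcal K|\lesssim d^{-\gamma k/2}\le1/d$. Hence \eqref{eq:remainder} is $O(1/d+\tau^4d^{3\gamma/2-1})=o(1/m)$.

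Finally, $\ba^\top\bc/\lambda$ has mean $\|\bc\|_2^2$ and variance at most $1/m$. Also ${\rm Var}(\hat p)\le1/m$, and $I^2$ is Lipschitz on $[0,1]$. With probability at least $0.9$, we thus have $\|\ba\|_2\le\tau$ and
\[
\Big|\big(I(\hat p)^2-\tilde S\big)-\big(I(p)^2-\|\bc\|_2^2\big)\Big|\lesssim\frac1{\lambda\sqrt m}+\frac1{\sqrt m}\lesssim\frac{\sqrt d}{\tau m}\le\frac{\eps^2}{C_1},
\]
where we used $\lambda\le1$. The quantity $I(p)^2-\|\bc\|_2^2$ is zero for halfspaces, and at least $\eps^2/64$ for $\eps$-far functions by Lemma \ref{lem:margin}. For large $C_1$ the tester is therefore correct, which completes the proof of Theorem \ref{thm:active}.\qed

\section{Concluding Remarks}\label{sec:conclude}
We have shown that testing halfspaces from Gaussian examples has sample complexity of order $\min\{\sqrt d/\eps^2,d^{3/4}/\eps\}$, and that debiasing a coarse pilot attains this bound. We have also determined the label complexity of active testing for $\eps\ge d^{-1/4+\gamma}$. Our results do not cover active testing for smaller $\eps$, where active learning of the pilot should become useful. They also use the Gaussian law in an essential way. It is known that small unknown perturbations of the covariance already raise the sample complexity to $\Omega(d^{2/3})$ for constant $\eps$ \cite{CFHS26}. It would be interesting to know whether the rate found here persists for all rotation-invariant distributions, the setting of \cite{Harms19}.

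\begin{thebibliography}{99}
\bibitem{BBBY12} M.-F. Balcan, E. Blais, A. Blum, and L. Yang. Active property testing. In \emph{FOCS}, 2012. arXiv:1111.0897.
\bibitem{BL13} M.-F. Balcan and P. M. Long. Active and passive learning of linear separators under log-concave distributions. In \emph{COLT}, 2013.
\bibitem{BR88} P. J. Bickel and Y. Ritov. Estimating integrated squared density derivatives: sharp best order of convergence estimates. \emph{Sankhy\=a A}, 50:381--393, 1988.
\bibitem{BHMZ20} O. Bousquet, S. Hanneke, S. Moran, and N. Zhivotovskiy. Proper learning, Helly number, and an optimal SVM bound. In \emph{COLT}, 2020. arXiv:2005.11818.
\bibitem{CM26} J. Chen and A. Mazumdar. Minimax optimal estimator and improved error rate for the MLE in logistic regression with Gaussian design. arXiv:2608.17260, 2026.
\bibitem{CDHNSY26} X. Chen, A. De, Y. Huang, S. Nadimpalli, R. A. Servedio, and T. Yang. Sublinear-query relative-error testing of halfspaces. In \emph{ICALP}, 2026. arXiv:2604.01557.
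\bibitem{CFHPS26} X. Chen, R. Ferreira Pinto Jr., N. Harms, S. Patel, and R. A. Servedio. Distribution-free halfspace testing with samples. arXiv:2608.11346, 2026.
\bibitem{CFHS26} X. Chen, R. Ferreira Pinto Jr., N. Harms, and R. A. Servedio. Distribution-robust halfspace testing. arXiv:2611.27062, 2026.
\bibitem{DS01} K. R. Davidson and S. J. Szarek. Local operator theory, random matrices and Banach spaces. In \emph{Handbook of the Geometry of Banach Spaces}, Vol.~1, pages 317--366, 2001.
\bibitem{Eldan15} R. Eldan. A two-sided estimate for the Gaussian noise stability deficit. \emph{Inventiones Mathematicae}, 201:561--624, 2015.
\bibitem{GGR98} O. Goldreich, S. Goldwasser, and D. Ron. Property testing and its connection to learning and approximation. \emph{Journal of the ACM}, 45(4):653--750, 1998.
\bibitem{Harms19} N. Harms. Testing halfspaces over rotation-invariant distributions. In \emph{SODA}, 2019. arXiv:1811.00139.
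\bibitem{KV18} W. Kong and G. Valiant. Estimating learnability in the sublinear data regime. In \emph{NeurIPS}, 2018. arXiv:1805.01626.
\bibitem{Long95} P. M. Long. On the sample complexity of PAC learning half-spaces against the uniform distribution. \emph{IEEE Transactions on Neural Networks}, 6(6):1556--1559, 1995.
\bibitem{MORS10} K. Matulef, R. O'Donnell, R. Rubinfeld, and R. A. Servedio. Testing halfspaces. \emph{SIAM Journal on Computing}, 39(5):2004--2047, 2010.
\bibitem{VC71} V. N. Vapnik and A. Ya. Chervonenkis. On the uniform convergence of relative frequencies of events to their probabilities. \emph{Theory of Probability and Its Applications}, 16(2):264--280, 1971.
\bibitem{Ver18} R. Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.
\end{thebibliography}

\appendix
\section{Gaussian Moment Bounds}
For $Z\sim N(0,1)$, $b\ge-1$ and $j\in\{0,1,2\}$,
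\begin{equation}\label{eq:mills}
\E[(Z-b)^j\one\{Z>b\}]=\varphi(b)\int_0^\infty s^je^{-bs-s^2/2}\,ds\asymp\frac{\varphi(b)}{(1+|b|)^{j+1}}.
\end{equation}
In particular, $\bar\Phi(b)\asymp\varphi(b)/(1+|b|)$ and $\E[Z-b]_+^2\asymp\bar\Phi(b)^3/\varphi(b)^2$. Moreover, the first two moments of $Z-b$ given $Z>b$ are $O(1)$.

\begin{lem}[Two nearby halfspaces]\label{lem:geometry}
There are universal constants $c_1,C>0$ with the following property. Let $\bu,\bv$ be unit vectors, $h=\one\{\bu^\top\bx>b\}$, $\ell=\bv^\top\bx-t$ and $g=\one\{\ell>0\}$. Assume that $p_h:=\bar\Phi(b)\le3/4$ and $0<\rho\le c_1p_h$, and that one of the following holds:
\begin{itemize}
\item[(i)] $\Prob(g\ne h)\le\rho$;
\item[(ii)] $\bu^\top\bv>0$, $\|(\bI_d-\bu\bu^\top)\bv\|_2\le\rho/\varphi(b)$ and $|t-b|\le\rho/\varphi(b)$.
\end{itemize}
Let $\bx_0:=\varphi(b)\bu/p_h$, and let $\bm\Pi$ be the projection onto ${\rm span}(\bu,\bv)$. Then
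\[
\E[\ell^2\one\{g\ne h\}]\le\frac{C\rho^3}{\varphi(b)^2},\qquad\E\big[\|\bm\Pi(\bx-\bx_0)\|_2^2\one\{g\ne h\}\big]\le C\rho.
\]
\end{lem}
\begin{proof}
Write $\bv^\top\bx=\alpha Z+\beta Z'$, where $Z=\bu^\top\bx$, $Z'$ is an independent $N(0,1)$ variable, $\alpha=\bu^\top\bv$ and $\beta=\sqrt{1-\alpha^2}$. We have $\alpha>0$ under (i) as well. Otherwise $\Prob(g=1\mid Z)$ is nonincreasing in $Z$, so $p_h-\rho\le\E[gh]\le p_h\E g\le p_h(p_h+\rho)$, which is false for small $c_1$. Thus
\[
\ell=\alpha(Z-b-a_0-a_1Z'),\qquad a_0:=t/\alpha-b,\quad a_1:=-\beta/\alpha.
\]
Let $A:=|a_0|+|a_1|$. By \eqref{eq:mills}, $\rho/\varphi(b)\le Cc_1/(1+|b|)$. We claim that $A\le C\rho/\varphi(b)$.

Under (ii), a small $c_1$ gives $\beta(1+|b|)\le1/2$. Then $|a_1|\le2\beta$ and $|a_0|\le2|t-b|+|b|\beta^2$, which proves the claim. Under (i), we use that $|a_0+a_1Z'|\ge A$ with probability at least $\bar\Phi(1)$, and that $\varphi\ge e^{-2}\varphi(b)$ within distance $1/(1+|b|)$ of $b$. Hence
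\[
\rho\ge\E\big|\bar\Phi(b+a_0+a_1Z')-\bar\Phi(b)\big|\ge c\,\varphi(b)\min\Big\{A,\frac1{1+|b|}\Big\}.
\]
For small $c_1$ the minimum must equal $A$, and the claim follows. Decreasing $c_1$ if necessary, we also have $A(1+|b|)\le1$.

On $\{g\ne h\}$, the variable $Z$ lies between $b$ and $b+a_0+a_1Z'$. So $|\ell|$ and $|Z-b|$ are at most $A(1+|Z'|)$ on this event. Since $\varphi(b)/p_h-b=O(1)$ by \eqref{eq:mills}, we also have $\|\bm\Pi(\bx-\bx_0)\|_2\le C(1+|Z'|)$ there. Finally, $\varphi(b+s)\le\varphi(b)e^{|bs|}$ gives
\[
\Prob(g\ne h\mid Z')\le A\varphi(b)(1+|Z'|)e^{1+|Z'|}.
\]
Integrating over $Z'$ bounds the two expectations by $CA^3\varphi(b)$ and $CA\varphi(b)$, as required.
\end{proof}

\section{Technical Lemmas}
\begin{lem}[Singular values {\cite[Theorem II.13]{DS01}}]\label{lem:singular}
Let $\bA$ be an $n\times k$ or $k\times n$ matrix of independent $N(0,1)$ entries, with $n\le k$. For every $a\ge0$, with probability at least $1-2e^{-a^2/2}$ its $n$ singular values lie within $\sqrt n+a$ of $\sqrt k$. In particular, $\E\|\bA\|_{\op}^2\le C(n+k)$.
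\end{lem}

\begin{lem}[Hanson--Wright inequality {\cite[Theorem 6.2.1]{Ver18}}]\label{lem:hw}
If $\bx$ is a standard Gaussian vector and $\bB$ is a square matrix, then for every $s\ge0$, with probability at least $1-2e^{-s}$,
\[
|\bx^\top\bB\bx-\tr\bB|\le C\big(\|\bB\|_{\rm F}\sqrt s+\|\bB\|_{\op}s\big).
\]
\end{lem}

\begin{lem}[Learning halfspaces]\label{lem:vc}
Consider $m$ i.i.d.\ examples from a distribution on $\R^d\times\{0,1\}$.
\begin{itemize}
\item[(i)] {\rm\cite{VC71}} As $m\to\infty$, the empirical error rates of halfspaces converge in probability to their true error rates, uniformly over $\cH$.
\item[(ii)] {\rm\cite[Theorem 12]{BHMZ20}} Let $\alpha,\beta\in(0,1)$. If the labels come from a halfspace and $m\ge C(d+\log(1/\beta))/\alpha$, then the hard-margin support vector machine has error at most $\alpha$ with probability at least $1-\beta$.
\end{itemize}
\end{lem}

\end{document}
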